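\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp homogenization of the obstacle problem]{Sharp rates in the homogenization of the obstacle problem and its free boundary}
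\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp homogenization rates for the normalized obstacle problem with bounded measurable coefficients. In periodic media, regular free boundaries converge in Hausdorff distance at the rate $\ep$, and contact sets converge in measure at this rate without any regularity assumption. In random media of finite range in dimension $d\geq3$, the rate is $\ep|\log\ep|^{1/d+o(1)}$, and the exponent $1/d$ is optimal. We also prove the large-scale regularity theorem of Aleksanyan and Kuusi with optimal exponents, and we answer a question of theirs in the negative: for some smooth periodic coefficients, the contact set has microscopic islands near every large-scale regular point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the speed at which the obstacle problem homogenizes. Let $d\geq2$, let $\a$ be a measurable field of symmetric matrices with $I_d\leq\a\leq\Lambda I_d$, and write $\a^\ep=\a(\cdot/\ep)$ for $\ep\in(0,\frac12)$. Let $\ahom$ be a constant symmetric matrix with the same bounds. We compare nonnegative weak solutions of
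\begin{equation}\label{e.eqs}
\nabla\cdot\a^\ep\nabla u^\ep=\chi_{\{u^\ep>0\}}
\qquad\text{and}\qquad
\nabla\cdot\ahom\nabla u=\chi_{\{u>0\}},
\end{equation}
which we call \emph{heterogeneous} and \emph{homogenized} solutions. A positive constant on the right-hand sides can be divided out. The contact set is $\varLambda(u)=\{u=0\}$, and the free boundary $\varGamma(u)$ is the part of $\partial\{u>0\}$ inside the domain. The half-space solutions are
\[
\HH=\Bigl\{h_e(x)=\frac{(x\cdot e)_+^2}{2\,e\cdot\ahom e}\ :\ |e|=1\Bigr\}.
\]
A point $y\in\varGamma(u)$ is \emph{regular} if $r^{-2}u(y+r\,\cdot)$ converges to an element of $\HH$ as $r\to0$.

Qualitative convergence of contact sets goes back to Codegone and Rodrigues~\cite{CR}; see also Kim and Mellet~\cite{KM} for the Hele-Shaw problem. The quantitative theory is due to Aleksanyan and Kuusi~\cite{AK}. Write $\omega(r)$ for the relative size of the correctors at scale $r$, which is of order $\ep/r$ in periodic media. They prove that $u^\ep-u$ is bounded by a small power of $\omega(1)$. Their theorem on the free boundary \cite[Theorem~1.2]{AK} applies at a point where the contact set has positive density on a range of large scales. For $\beta<\frac12$ and each $r$ above a minimal scale, it gives $h^{(r)}\in\HH$ with
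\begin{equation}\label{e.AK}
\|u^\ep-h^{(r)}\|_{L^\infty(B_s)}\leq Cs^2\Bigl(s^\beta\inf_{h'\in\HH}\|u^\ep-h'\|_{L^2(B_1)}+\omega(r)^\alpha\Bigr),
\qquad r\leq s<\tfrac12,
\end{equation}
where $\alpha>0$ is small and not explicit. They leave optimal rates aside. They also ask whether, for smooth periodic coefficients, the free boundary near such a point is uniformly regular in the classical sense.

For the Laplacian with an oscillating obstacle, Abedin and Feldman~\cite{AF} bound the displacement of a regularized free boundary by the square root of the uniform error. The square root is what non-degeneracy provides. For~\eqref{e.eqs} in periodic media this method cannot give more than $\sqrt\ep$, and we know of no earlier estimate that does.

\subsection{Assumptions on the coefficients}

A \emph{corrector pair} in a ball $B$ consists of bounded functions $\phi_k\in H^1(B)$ and bounded skew-symmetric matrix fields $\bS_k$, $1\leq k\leq d$, such that
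\begin{equation}\label{e.pair}
\a^\ep(e_k+\nabla\phi_k)=\ahom e_k+\nabla\cdot\bS_k\quad\text{in }B.
\end{equation}
Its \emph{size} is the supremum of $|\phi|+|\bS|$. Let $\cE(B)$ be the infimum of these sizes divided by the radius of $B$. We consider three classes of media.

\emph{General media.} Let $\nu\in(0,1]$ and let $\omega$ be a positive function such that $t^\nu\omega(t)$ is nonincreasing. We call $\omega$ a \emph{rate at} $x$ if $\cE(B_t(x))\leq\omega(t)$ for $t\in(0,2]$, and we set
\[
D(s)=\int_0^s\min\{1,\omega(t)\}\,dt.
\]
This is the framework of~\cite{AK}, with uniform norms in place of mean-square norms. By H\"older estimates and interpolation, that change only affects the value of $\nu$.

\emph{Periodic media.} The field $\a$ is $\Z^d$-periodic and $\ahom$ is its homogenized matrix.

\emph{Random media.} The field $\a$ is $\Z^d$-stationary with a finite range of dependence, and $\ahom$ is its homogenized matrix. Our statements on random media hold outside an event that does not depend on the solutions and has probability $O(\ep^n)$ for every $n$.

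For the last two classes we fix any $\kappa>0$ and put
\[
\w_\ep=\begin{cases}
\ep&\text{in periodic media},\\
\ep|\log\ep|^{\frac1d+\kappa}&\text{in random media, }d\geq3,\\
\ep|\log\ep|^3&\text{in random media, }d=2.
\end{cases}
\]
In random media, constants may also depend on $\kappa$ and on the range of dependence.

\subsection{Summary of main results}

The first theorem is the sharp form of~\eqref{e.AK}.

\begin{theorem}\label{t.flat}
Let $\vartheta\in(0,1)$. There exist $r_0(\vartheta,d,\Lambda)\in(0,1)$ and $C(\vartheta,\nu,d,\Lambda)$ with the following property. Let $\omega$ be a rate at the origin, and let $u^\ep$ be a heterogeneous solution in $B_4$ with
\begin{equation}\label{e.density}
0\in\varGamma(u^\ep),\qquad|\varLambda(u^\ep)\cap B_{r_0}|\geq\vartheta|B_{r_0}|.
\end{equation}
Then there is $h\in\HH$ such that, for every $s\in(0,\frac12]$,
\begin{equation}\label{e.flat}
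\|u^\ep-h\|_{L^\infty(B_s)}\leq Cs^3\inf_{h'\in\HH}\|u^\ep-h'\|_{L^2(B_1)}+CsD(s).
\end{equation}
In periodic and random media, the same holds with $\min\{s,\w_\ep\}$ in place of $D(s)$.
\end{theorem}

If $\omega(t)=(\ep/t)^\nu$ with $\nu<1$, then $sD(s)\leq Cs^2\omega(s)$. So in this case, and in periodic media, \eqref{e.AK} holds with $\alpha=\beta=1$, with $\omega(s)$ in place of $\omega(r)$, and with one half-space solution for all scales. In general at most a logarithm is lost. Indeed, pairs restrict to smaller balls, so $t\omega(t)$ may be assumed nondecreasing, and then $D(s)\leq s\omega(s)(1+|\log\omega(s)|)$.

The second theorem gives the rates for the Dirichlet problem. We write $d_H$ for the Hausdorff distance and $\triangle$ for the symmetric difference.

\begin{theorem}\label{t.rates}
Let $U\Subset B_1$ be a smooth domain, $V\Subset U$, and $0\leq g\in W^{2,\infty}(U)$. Let $u^\ep$ and $u$ solve~\eqref{e.eqs} in $U$ with boundary values $g$. Let $\w=\w_\ep$ in periodic and random media, and $\w=D(1)$ if $\omega$ is a rate at every point of $B_1$. There is $C(U,V,g,\ahom,\nu,d,\Lambda)$ such that the following hold when $\w\leq1/C$.
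\begin{enumerate}
\item[(i)] $\|u^\ep-u\|_{L^\infty(U)}+|(\varLambda(u^\ep)\triangle\varLambda(u))\cap V|\leq C\w$.
\item[(ii)] If $g>0$ on $\partial U$, and $\varGamma(u)$ is nonempty and consists of regular points, then
\[
d_H\bigl(\varGamma(u^\ep),\varGamma(u)\bigr)\leq C\w.
\]
\end{enumerate}
\end{theorem}

Part (i) allows $\varGamma(u)$ to have arbitrary singularities. The third theorem answers the question of Aleksanyan and Kuusi.

\begin{theorem}\label{t.islands}
For each $d\geq2$ there is a smooth, periodic, scalar field $\a$ with the following properties.
\begin{enumerate}
\item[(i)] There is $C(\vartheta,d)$ such that, for every solution in $B_4$ satisfying~\eqref{e.density} and every $s\in[C\ep,1/C]$, the ball $B_s$ contains at least $C^{-1}(s/\ep)^{d-1}$ connected components of $\varLambda(u^\ep)$. Each contains a ball of radius $\ep/16$ and has diameter less than $\ep/2$.
\item[(ii)] For every small $\ep$ there are a solution $u^\ep$ and a point $x_0$ at which~\eqref{e.density} holds with $\vartheta=\frac14$, although $\varLambda(u^\ep)$ has measure zero in a neighborhood of $x_0$.
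\end{enumerate}
\end{theorem}

Thus the free boundary is not flat at scale $\ep$, and a large-scale regular point can be singular in the classical sense. The example uses a large ellipticity ratio. For coefficients with small oscillation, see the flatness results of Blank and Hao~\cite{BH2}. Holes in non-contact sets of smooth operators also occur in the work of N.~Armstrong and Blank on mean value sets~\cite{AB}.

The last theorem shows that the bounds above are sharp.

\begin{theorem}\label{t.sharp}
In \textup{(i)} and \textup{(ii)}, let $u^\ep$ and $u$ be as in Theorem~\ref{t.rates}\textup{(ii)}.
\begin{enumerate}
\item[(i)] For the field of Theorem~\ref{t.islands} and all small $\ep$, both $d_H(\varGamma(u^\ep),\varGamma(u))$ and $|\varLambda(u^\ep)\triangle\varLambda(u)|$ are at least $c\ep$.
\item[(ii)] Let $\a$ equal $I_d$ or $\Lambda I_d$ on each unit lattice cube, independently and with equal probability, where $\Lambda\geq\Lambda_0(d)$. With probability tending to one as $\ep\to0$,
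\[
d_H\bigl(\varGamma(u^\ep),\varGamma(u)\bigr)\geq c\,\ep|\log\ep|^{1/d}.
\]
\item[(iii)] For $d=2$ there is a smooth field for which $C\ep/t$ is a rate at every point, with solutions satisfying~\eqref{e.density} for $\vartheta=\frac14$ and small $\ep$, such that
\[
\|u^\ep-h\|_{L^\infty(B_s)}\geq c\,\ep s\log(s/\ep)\qquad\text{for all }h\in\HH,\ s\in[C\ep,\tfrac12],
\]
while the infimum in~\eqref{e.flat} is $O(\ep|\log\ep|)$.
\end{enumerate}
\end{theorem}

By (iii), the logarithmic loss in general media is real: bounded correctors alone do not give the periodic estimate. Two points remain open in random media. We do not know whether $\kappa$ can be taken to be zero for $d\geq3$, and we do not expect our power of the logarithm to be optimal for $d=2$.

\subsection{Organization of the paper}

The proofs rest on one observation. Near a regular point, an error of height $\delta$ in a ball of radius $r$ moves the free boundary by $\delta/r$, and not by $\sqrt\delta$. These displacements are summed over dyadic scales. In periodic and random media a second-order cancellation makes the terms decay at large scales.

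Section~\ref{s.back} collects the background and the comparison principles. Section~\ref{s.hom} contains the homogenization estimates and the proof of Theorem~\ref{t.rates}(i). Section~\ref{s.fb} proves Theorems~\ref{t.flat} and~\ref{t.rates}(ii). The cancellation is verified in Section~\ref{s.media}. Islands are constructed in Section~\ref{s.islands}, and the appendix gives two explicit solutions.

\section{Background theory}\label{s.back}

\subsection{Notation}

We write $L=\nabla\cdot\a^\ep\nabla$ and $\bar L=\nabla\cdot\ahom\nabla$. Repeated indices are summed, and $(\nabla\cdot\bS)_i=\partial_j\bS_{ij}$. Underlined norms are averaged. The constants $C$ and $c$ depend on $(d,\Lambda)$ and on the parameters of the statement being proved. Linear elliptic estimates are taken from~\cite{GT}. We often rescale by $u\mapsto r^{-2}u(x_0+r\,\cdot)$, which divides the size of a corrector pair by $r$.

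\subsection{The obstacle problem with measurable coefficients}

This subsection applies to both $L$ and $\bar L$. We use the following facts from Blank and Hao~\cite{BH1}; see also \cite[Section~2]{AK}. The Dirichlet problem with nonnegative continuous $H^1$ data in a smooth domain has a unique solution, which is continuous up to the boundary and monotone in the data. The free boundary has measure zero. Every solution satisfies
\begin{align}
\sup_{B_r(x)}u&\leq C\bigl(\inf_{B_r(x)}u+r^2\bigr)&&\text{if $B_{2r}(x)$ lies in the domain},\label{e.harnack}\\
\sup_{B_r(x)}u&\geq cr^2&&\text{if $B_r(x)$ lies in the domain and }x\in\overline{\{u>0\}}.\label{e.nondeg}
\end{align}

Part (b) of the next lemma adapts the barrier that Caffarelli uses for directional monotonicity~\cite{C98}. Part (c) is a form of the stability in measure studied in~\cite{B01}.

\begin{lemma}\label{l.comp}
Let $u$ and $v$ be solutions for the same operator $L$ in a bounded domain $U$, continuous up to the boundary.
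\begin{enumerate}
\item[(a)] Let $z\in H^1_{\rm loc}(U)\cap C(\overline U)$ satisfy $Lz=\chi_E$. If $z\geq-\delta$ in $U$, $z\leq\delta$ in $U\setminus E$, and $|u-z|\leq\delta$ on $\partial U$, then $|u-z|\leq\delta$ in $U$.
\item[(b)] There is $c_0>0$ such that, if $U=B_r$, $b>0$, and $(1+b)u\leq v+c_0br^2$ on $\partial B_r$, then $u\leq v$ in $B_{r/2}$.
\item[(c)] The function $|u-v|$ is a subsolution. If $U=B_r$ and $\theta<1$, then
\[
|(\varLambda(u)\triangle\varLambda(v))\cap B_{\theta r}|\leq C(\theta)\,r^{d-2}\|u-v\|_{L^\infty(B_r)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In $\{u-z>\delta\}$ we have $u>0$, so $L(u-z)\geq0$ there. The set $\{z-u>\delta\}$ lies in $E$, so $L(z-u)\geq0$ there. Both sets are empty by the maximum principle.

(b) Let $q$ be the solution in $B_r$ with boundary value $c_0r^2$. Then $q\leq c_0r^2$, so $q=0$ in $B_{r/2}$ by~\eqref{e.nondeg} if $c_0$ is small. The function $Z=(1+b)u-v-bq$ is nonpositive on $\partial B_r$. In $\{Z>0\}$ we have $u>0$, hence $LZ\geq(1+b)-1-b=0$. Therefore $Z\leq0$.

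(c) Kato's inequality gives $L|u-v|\geq\sgn(u-v)L(u-v)=\chi_{\varLambda(u)\triangle\varLambda(v)}$. Test this with a cutoff function and apply the Caccioppoli inequality to $|u-v|$.
\end{proof}

\subsection{The obstacle problem with constant coefficients}

The following definition records what we need to know near a regular point. Put $K=4\Lambda$.

\begin{definition}
A homogenized solution $u$ is \emph{graphical} in a ball $B$ of radius $r$ if there are a unit vector $e$ and a function $f\in C^3(e^\perp)$ with $|\nabla f|+r|\nabla^2f|+r^2|\nabla^3f|\leq1$, such that $\ell(x)=x\cdot e-f(x-(x\cdot e)e)$ satisfies, in $B$,
\begin{gather*}
K^{-1}\ell_+^2\leq u\leq K\ell_+^2,\qquad\partial_eu\geq K^{-1}\ell_+,\qquad|\nabla u|\leq K\ell_+,\\
|\nabla^2u|+r|\nabla^3u|\leq K\quad\text{where }\ell>0.
\end{gather*}
We then write $u^t=u(\cdot+te)$. This translate is graphical with $\ell+t$ in place of $\ell$.
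\end{definition}

The property passes to smaller balls and is invariant under rescaling. We use four classical facts about homogenized solutions; see \cite{C77,C81,C98,KN,PSU}.
\begin{enumerate}
\item[(C1)] On a compact subset of the domain, $|\nabla^2u|\leq C$ and $|\nabla u|\leq C\sqrt u$. Here $C$ depends on the subset, the domain and $\sup u$.
\item[(C2)] With the same dependence, the part of $\{0<u<t^2\}$ in that subset has measure at most $Ct$.
\item[(C3)] There is $r_0(\vartheta,d,\Lambda)\in(0,1)$ such that, if $u$ is a solution in $B_1$ with $0\in\varGamma(u)$ and $|\varLambda(u)\cap B_{r_0}|\geq\vartheta|B_{r_0}|$, then $0$ is regular.
\item[(C4)] There are $\eta_0,\rho_0>0$, depending on $(d,\Lambda)$, such that $u$ is graphical in $B_{\rho_0r}$ whenever $\|u-h\|_{L^\infty(B_r)}\leq\eta_0r^2$ for some $h\in\HH$.
\end{enumerate}
Fact (C4) restates the theorem that a flat free boundary is a smooth graph and that $u$ is smooth up to it, with uniform estimates. On the graph, $\nabla^2u=\n\otimes\n/(\n\cdot\ahom\n)$, where $\n$ is the normal. The inequalities in the definition follow by integrating in the direction $e$.

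We note two consequences of the definition. First, let $\phi$ be a vector field with $|\phi|\leq\mu\leq r$, and write
\[
Tu=u+\phi\cdot\nabla u.
\]
If $b>0$ and $\tau=4K^2br$, then
\begin{equation}\label{e.shift}
(1+b)\,Tu^t\leq Tu^{t+\tau}+K\mu\tau\qquad\text{where }\ell+t\leq3r,
\end{equation}
as long as the translated points stay in $B$. Indeed, $b\,Tu^t\leq4Kbr(\ell+t)_+\leq u^{t+\tau}-u^t$, and $|\nabla u^{t+\tau}-\nabla u^t|\leq K\tau$.

Second, if $u$ is graphical in $B_r$ and $0\in\varGamma(u^\ep)$, then
\begin{equation}\label{e.locate}
m^2\leq C\|u^\ep-u\|_{L^\infty(B_m)},\qquad m=\min\{|\ell(0)|,r\}.
\end{equation}
If $\ell(0)>0$, evaluate at the origin. If $\ell(0)<0$, then $u=0$ in $B_{m/2}$, and we apply~\eqref{e.nondeg} to $u^\ep$.

\begin{lemma}\label{l.taylor}
Let $u$ be a homogenized solution in $B_1$ that is graphical in $B_\rho$, $\rho\leq\frac12$. For each $y\in\varGamma(u)\cap B_{\rho/4}$ there is $h\in\HH$ such that
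\[
\|u(y+\cdot)-h\|_{L^\infty(B_s)}\leq C(\rho)\,s^3\inf_{h'\in\HH}\|u-h'\|_{L^2(B_1)}\qquad\text{for }s\leq\rho/100.
\]
\end{lemma}

\begin{proof}
Let $k$ be the supremum of $|\nabla^3u|$ over $\{u>0\}\cap B_{\rho/2}$, and let $h'=h_{e'}$. For a unit vector $\xi\perp e'$, the function $\partial_\xi u=\partial_\xi(u-h')$ is $\bar L$-harmonic in $\{u>0\}$ and vanishes on $\varGamma(u)$. The boundary Schauder estimate and the Caccioppoli inequality for $|u-h'|$ bound $\nabla^2\partial_\xi u$ by $C\|u-h'\|_{L^2(B_1)}$. The equation $\bar L\partial_{e'}u=0$ controls the remaining derivative $\partial_{e'}^3u$. Hence $k\leq C\|u-h'\|_{L^2(B_1)}$.

Let $\n$ be the normal at $y$ pointing into $\{u>0\}$. The quadratic Taylor polynomial at $y$ is $P=((x-y)\cdot\n)^2/(2\,\n\cdot\ahom\n)$. In $\overline{\{u>0\}}\cap B_{2s}(y)$ we have $|u-P|+s|\nabla(u-P)|\leq Cks^3$. Since $\nabla u=0$ on $\varGamma(u)$, we get $|(x-y)\cdot\n|\leq Cks^2$ on $\varGamma(u)\cap B_{2s}(y)$. Following lines parallel to $e$, we see that in $B_s(y)$ the sets $\{u>0\}$ and $\{(x-y)\cdot\n>0\}$ differ only inside this strip. There $P\leq Ck^2s^4\leq Cks^3$. So $h=h_\n$ has the required property.
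\end{proof}

\subsection{Two-scale expansions}

Given a corrector pair, we use its $\phi$ in the definition of $T$ and set
\[
M_k=\phi_k\a^\ep-\bS_k,\qquad Q_{ijk}=(e_i+\nabla\phi_i)\cdot M_ke_j.
\]
Each $x_k+\phi_k$ is $L$-harmonic, so $\phi$ is locally H\"older continuous. For $z\in W^{2,2d}$, the product rule and~\eqref{e.pair} give
\begin{equation}\label{e.twoscale}
\a^\ep\nabla Tz=\ahom\nabla z+M_k\nabla\partial_kz+\nabla\cdot(\bS_k\partial_kz).
\end{equation}
The last term is divergence free, by skew-symmetry.

\begin{definition}
Let $0<\mu\leq\lambda$. \emph{Condition}~(B) holds in a ball $B$ if there is a corrector pair in $B$ of size at most $\mu$ with the following property. For each ball $B_r(x)\subset B$ with $r\geq\lambda$, there is a constant tensor with $\bc_{ijk}=-\bc_{kji}$ such that
\begin{equation}\label{e.B}
\Bigl|\fint_{B_r(x)}\Theta\,(Q-\bc)\Bigr|\leq\mu\Bigl(\frac\lambda r\Bigr)^{1/6}
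\quad\text{for all }\Theta\in C^1_c(B_r(x))\text{ with }|\nabla\Theta|\leq\frac1r.
\end{equation}
We then write $\bar\mu=\mu(1+\log(\lambda/\mu))$.
\end{definition}

The antisymmetry of $\bc$ expresses the known fact that the symmetrized third-order effective tensor vanishes for symmetric coefficients; see for instance~\cite{BFFO}. The next proposition is proved in Section~\ref{s.media}.

\begin{proposition}\label{p.media}
In periodic and random media, \textup{(B)} holds in $B_4$ with $\bar\mu\leq C\w_\ep$.
\end{proposition}

\section{Homogenization of the obstacle problem}\label{s.hom}

\subsection{Closeness of the solutions}

Lemma~\ref{l.comp}(a) transfers linear homogenization estimates to the obstacle problem without loss. The duality step in (a) below is borrowed from the linear theory, cf.~\cite{AKbook}.

\begin{proposition}\label{p.first}
\begin{enumerate}
\item[(a)] Let $u^\ep$ be a heterogeneous solution in $B_{2r}$, and let $u$ be the homogenized solution in $B_r$ equal to $u^\ep$ on $\partial B_r$. Then
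\[
\|u^\ep-u\|_{L^\infty(B_r)}\leq C\,\cE(B_{2r})\bigl(r^2+\|u^\ep\|_{L^\infty(B_{2r})}\bigr).
\]
\item[(b)] In the setting of Theorem~\ref{t.rates}, $\|u^\ep-u\|_{L^\infty(U)}\leq C(U)\,\cE(B_1)(1+\|g\|_{W^{2,\infty}(U)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $r=1$, $A=1+\sup u^\ep$ and $E=\{u^\ep>0\}$. Take a pair in $B_2$ of size $\mu$. We may assume $\mu\leq1$, since $0\leq u\leq A$. For $\varphi\in C_c^\infty(B_{7/4})$, test the equation of $u^\ep$ with $T\varphi$. By~\eqref{e.twoscale},
\[
-\int\chi_E\,(\varphi+\phi\cdot\nabla\varphi)=\int\nabla u^\ep\cdot(\ahom\nabla\varphi+M_k\nabla\partial_k\varphi).
\]
With the Caccioppoli inequality, this gives
\[
|\langle\bar Lu^\ep-\chi_E,\varphi\rangle|\leq C\mu A\|\varphi\|_{H^2}\leq C\mu A\|\bar L\varphi\|_{L^2}.
\]
By the Riesz theorem, $\bar Lu^\ep-\chi_E=\bar Lw$ in $B_{7/4}$ for some $w$ with $\|w\|_{L^2}\leq C\mu A$. Then $z=u^\ep-w$ solves $\bar Lz=\chi_E$, so $\|z\|_{W^{2,2d}(B_{3/2})}\leq CA$. By~\eqref{e.twoscale},
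\[
L(u^\ep-Tz)=-\nabla\cdot(M_k\nabla\partial_kz),\qquad
\|u^\ep-Tz\|_{L^2(B_{3/2})}+\|M_k\nabla\partial_kz\|_{L^{2d}(B_{3/2})}\leq C\mu A.
\]
The local boundedness estimate yields $|u^\ep-Tz|\leq C\mu A$ in $B_1$, and therefore $|u^\ep-z|\leq C\mu A$. Now Lemma~\ref{l.comp}(a), applied to $\bar L$, gives $|u-z|\leq C\mu A$.

(b) Let $A=1+\|g\|_{W^{2,\infty}}$, so that $\|u\|_{W^{2,2d}(U)}\leq CA$. Take a pair in $B_1$ of size $\mu$, and let $\psi\in H^1_0(U)$ solve
\begin{equation}\label{e.psi}
L\psi=-\nabla\cdot(M_k\nabla\partial_ku).
\end{equation}
Then $|\psi|\leq C\mu A$. The function $z=Tu+\psi$ satisfies $Lz=\chi_{\{u>0\}}$ and $|z-u|\leq C\mu A$. Apply Lemma~\ref{l.comp}(a) to $L$.
\end{proof}

\subsection{Lifting homogenized solutions}

We now go in the opposite direction. We construct a heterogeneous solution near a given homogenized one, and we choose its boundary values so that there is no boundary layer.

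\begin{proposition}\label{p.lift}
Let $u$ be a homogenized solution in $B_{2r}$ with $u\leq Ar^2$, and take a corrector pair in $B_{2r}$ of size at most $\mu\leq r$. There is a heterogeneous solution $v$ in $B_r$, continuous up to the boundary, with $\|v-Tu\|_{L^\infty(B_r)}\leq C(A)\mu r$. If the pair is as in \textup{(B)}, then for some $\gamma(d,\Lambda)\in(0,1)$,
\[
\|v-Tu\|_{L^\infty(B_r)}\leq C(A)\,\delta(r),\qquad\delta(r):=\mu r\min\{1,\lambda/r\}^\gamma.
\]
\end{proposition}

The function $\delta$ is increasing, and
\begin{equation}\label{e.sum}
\sum_{k\geq0,\ 2^{-k}\geq\mu}2^k\delta(2^{-k})\leq C\bar\mu.
\end{equation}

\begin{proof}
\emph{Step 1.} Let $r=1$. By (C1), $|\nabla^2u|\leq C$ and $|\nabla u|\leq C\sqrt u$ in $B_{7/4}$. Hence $Tu\geq-C\mu^2$, and $Tu=0$ on $\varLambda(u)$. Let $\psi\in H_0^1(B_1)$ solve~\eqref{e.psi}. The energy estimate and the global H\"older estimate give, for some $\alpha(d,\Lambda)>0$,
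\begin{equation}\label{e.psibound}
\|\nabla\psi\|_{L^2(B_1)}+\|\psi\|_{C^{0,\alpha}(\overline B_1)}\leq C\mu.
\end{equation}
Let $v$ be the heterogeneous solution with boundary values $(Tu)_+$. Lemma~\ref{l.comp}(a) with $z=Tu+\psi$ gives
\[
\|v-Tu\|_{L^\infty(B_1)}\leq C\mu^2+2\|\psi\|_{L^\infty(B_1)}.
\]
This proves the first claim, and the second when $\lambda\geq1$. Now let $\lambda<1$. By~\eqref{e.psibound} and interpolation, it suffices to show that $\|\psi\|_{L^2(B_1)}\leq C\mu\lambda^{1/36}$.

\emph{Step 2.} Let $\tau=\lambda^{1/9}/8$, and let $H$ be the Hessian of a mollification of $u$ at scale $\tau$. Then $|H|+\tau|\nabla H|\leq C$ in $B_1$. For $|y|\leq\tau$, Lemma~\ref{l.comp}(c) bounds $\bar L(u(\cdot+y)-u)$ in $L^2(B_{9/8})$ by $C\tau^{1/2}$. The interior $H^2$ estimate then gives
\begin{equation}\label{e.H}
\|H-\nabla^2u\|_{L^2(B_1)}\leq C\tau^{1/2}.
\end{equation}

\emph{Step 3.} Let $F\in H_0^1(B_1)$ solve $\bar LF=\psi$. By~\eqref{e.psibound} and the Schauder estimate, $\|F\|_{C^2(\overline B_1)}\leq C\mu$. Multiplying $F$ by a cutoff equal to one in $B_{1-\tau}$, we obtain $p\in C_c^2(B_1)$ with
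\[
|\nabla p|+\tau|\nabla^2p|\leq C\mu,\qquad\|\nabla(p-F)\|_{L^2(B_1)}\leq C\mu\tau^{1/2}.
\]
We test~\eqref{e.psi} with $Tp$. By the symmetry of $\a^\ep$ and~\eqref{e.twoscale},
\[
\int\nabla Tp\cdot\a^\ep\nabla\psi=\int\nabla\psi\cdot(\ahom\nabla p+M_i\nabla\partial_ip)=-\int\psi^2+O(\mu^2\tau^{1/2}+\mu^3/\tau).
\]
The Caccioppoli inequality gives $\|Q\|_{L^2(B_1)}\leq C\mu$. Using $\nabla Tp=(e_i+\nabla\phi_i)\partial_ip+\phi_i\nabla\partial_ip$ and~\eqref{e.H}, we get
\[
\int\nabla Tp\cdot M_k\nabla\partial_ku=\int Q_{ijk}\,\partial_ip\,H_{jk}+O(\mu^2\tau^{1/2}+\mu^3/\tau).
\]
The two left-hand sides sum to zero. Moreover $\int\bc_{ijk}\partial_ip\,H_{jk}=-\int p\,\bc_{ijk}\partial_iH_{jk}=0$, because $\partial_iH_{jk}$ is symmetric in $i$ and $k$. So we may replace $Q$ by $Q-\bc$ and apply~\eqref{e.B} to the functions $\partial_ip\,H_{jk}$, whose gradients are at most $C\mu/\tau$. As $\mu\leq\lambda<1$, we conclude that
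\[
\int\psi^2\leq C\mu^2(\tau^{1/2}+\lambda^{1/6}/\tau)\leq C\mu^2\lambda^{1/18}.\qedhere
\]
\end{proof}

\subsection{Closeness of the contact sets}

\begin{proof}[Proof of Theorem~\ref{t.rates}\textup{(i)}]
The uniform estimate follows from Proposition~\ref{p.first}(b), since $\cE(B_1)\leq C\w$. For the contact sets, let $\sigma>0$ be small. In periodic and random media, let $T$ and $\delta$ come from (B), and let $r_*=\mu/\sigma$. In general media, put $Tu=u$, $\delta(r)=r^2\omega(r)$ and $r_*=\sup\{r:\omega(r)>\sigma\}$. In both cases $r_*\leq C\w/\sigma$, the function $\delta(r)/r^2$ is nonincreasing and at most $\sigma$ for $r>r_*$, and the sum of $\delta(r)/r$ over dyadic $r\in(r_*,1]$ is at most $C\w$.

Cover $V$ by dyadic cubes of a fixed small side, and consider these cubes and their descendants of side $r>r_*$. For such a cube $\square$, let $B_\square$ be the concentric ball of radius $dr$. The initial side is chosen so that all the balls $4B_\square$ lie in a fixed compact subset of $U$. Call $\square$ \emph{active} if $0<u<r^2$ at some point of $B_\square$.

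If $\square$ is active, then $u\leq Cr^2$ in $2B_\square$ by~\eqref{e.harnack}. Proposition~\ref{p.lift} gives a heterogeneous solution $v_\square$ in $B_\square$ with $|v_\square-Tu|\leq C\delta(r)$. By~\eqref{e.nondeg} and (C1), $2B_\square$ contains a ball of radius $cr$ in which $0<u<Cr^2$. Hence (C2) shows that there are at most $Cr^{1-d}$ active cubes of side $r$.

If $\square$ is not active, then either $u=0$ in $B_\square$ or $u\geq r^2$ in $B_\square$. In the second case $Tu\geq r^2/2$, by (C1) and the smallness of $\sigma$. In either case, a heterogeneous solution $v$ with $|v-Tu|\leq cr^2$ in $B_\square$ has the same contact set as $u$ in $\square$. In the first case this follows from~\eqref{e.nondeg}.

We estimate $|(\varLambda(v)\triangle\varLambda(u))\cap\square|$ recursively, starting from the initial cubes and $v=u^\ep$. An inactive cube contributes nothing, provided that $\sigma$ and $\w$ are small. On an active cube we replace $v$ by $v_\square$ and pass to the children of $\square$. By Lemma~\ref{l.comp}(c), the replacement costs $C\w$ for an initial cube and $Cr^{d-2}\delta(r)$ for a later one. The active cubes of the last generation contribute at most their volume. The total is at most
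\[
C\w+C\sum_r r^{1-d}\,r^{d-2}\delta(r)+Cr_*\leq C\w.\qedhere
\]
\end{proof}

\section{Large-scale regularity and homogenization of the free boundary}\label{s.fb}

The main result of this section says that, at every scale, $u^\ep$ is close to one fixed translate of the homogenized solution.

\begin{proposition}\label{p.core}
For $A\geq1$ there are $\sigma>0$ and $C$, depending on $(A,\nu,d,\Lambda)$, with the following property. Let $u$ be graphical in $B_4$, and let $u^\ep$ be a heterogeneous solution in $B_4$ with $0\in\varGamma(u^\ep)$. Assume one of the following.
\begin{enumerate}
\item[(a)] The function $\omega$ is a rate at the origin, $\omega(1)\leq\sigma$, and $\|u^\ep-u\|_{L^\infty(B_4)}\leq A\omega(1)$.
\item[(b)] Condition \textup{(B)} holds in $B_4$, $\bar\mu\leq\sigma$, and $\|u^\ep-u\|_{L^\infty(B_4)}\leq A\mu$. In this case let $D(s)=\min\{s,\bar\mu\}$.
\end{enumerate}
Then $t_*=-\ell(0)$ satisfies
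\[
|t_*|\leq CD(1),\qquad\|u^\ep-u^{t_*}\|_{L^\infty(B_s)}\leq CsD(s)\quad\text{for all }s\leq\tfrac12.
\]
\end{proposition}

In both cases $D$ is concave and $D(0)=0$. Also, $u^\ep$ and $u^{t_*}$ are at most $Cs^2$ in $B_s$. So the second estimate is trivial at scales where $D(s)\geq cs$.

\subsection{Improvement of the approximation by translates}

Case (a) is an excess decay argument in the manner of \cite{AL,AS}, with the translates of $u$ as the comparison class. It uses the following lemma; see~\cite{SS} for related stability results.

\begin{lemma}\label{l.stab}
Let $\theta\leq\theta_0(d,\Lambda)$. Let $u$ be graphical in $B_1$ with $|\ell(0)|\leq\theta$, and let $v$ be a homogenized solution with $\|v-u\|_{L^\infty(B_1)}\leq\eta\leq\theta^2$. Then there is $t$ with $|t|\leq C\eta$ and $\|v-u^t\|_{L^\infty(B_\theta)}\leq C\theta^2\eta$.
\end{lemma}

\begin{proof}
Take $r=\frac12$, $\phi=0$ and $b=8\eta/c_0\leq1$ in~\eqref{e.shift}, so that $\tau=C\eta$. In $\overline B_{1/2}$ we obtain $(1+b)v\leq u^\tau+2\eta$ and $(1+b)u^{-\tau}\leq v+\eta$. Lemma~\ref{l.comp}(b) gives
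\[
u^{-\tau}\leq v\leq u^\tau\quad\text{in }B_{1/4}.
\]
Thus $w=v-u$ is $\bar L$-harmonic in $W=B_{1/4}\cap\{\ell>\tau\}$, while $u$ and $v$ are at most $4K\tau^2$ in $B_{1/4}\setminus W$. Let $w_0$ be $\bar L$-harmonic in $W$ with boundary values $\sgn(w)(|w|-4K\tau^2)_+$. Then $|w-w_0|\leq C\eta^2$, $|w_0|\leq\eta$, and $w_0=0$ on $\{\ell=\tau\}$. The boundary Schauder estimate gives $\|w_0\|_{C^2(\overline W\cap B_{1/8})}\leq C\eta$.

Let $y=(\tau-\ell(0))e$, so that $\ell(y)=\tau$ and $|y|\leq C\theta$. The function $p=\partial_eu^{-\tau}$ has bounded second derivatives in $W$, vanishes on $\{\ell=\tau\}$, and satisfies $\partial_ep(y)\geq K^{-1}$. Both $\nabla w_0(y)$ and $\nabla p(y)$ are normal to $\{\ell=\tau\}$. Hence $\nabla w_0(y)=t\nabla p(y)$ with $|t|\leq C\eta$, and $|w_0-tp|\leq C\eta\theta^2$ in $W\cap B_\theta$. Since $|u^t-u-tp|\leq C\eta^2$, the claim holds in $W\cap B_\theta$. In $B_\theta\setminus W$, both $v$ and $u^t$ are at most $C\eta^2$.
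\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.core} in case \textup{(a)}]
We will choose $\theta$, then $A_1\geq A$, and then $\sigma$. Let $r_k=\theta^k$, and let $N\geq1$ be the first index with $\omega(r_N)>\sigma$. We construct $t_0=0,t_1,\dots,t_N$ with
\begin{equation}\label{e.induct}
\|u^\ep-u^{t_k}\|_{L^\infty(B_{r_k})}\leq A_1r_k^2\omega(r_k),\qquad|t_{k+1}-t_k|\leq CA_1r_k\omega(r_k).
\end{equation}
Suppose that $t_k$ has been found and $k<N$. For small $\sigma$ we have $|t_k|\leq1$, so $u^{t_k}$ is graphical in $B_{r_k}$, and~\eqref{e.locate} gives
\begin{equation}\label{e.near}
|t_k-t_*|=|\ell(0)+t_k|\leq\theta r_k.
\end{equation}
By Proposition~\ref{p.first}(a) and~\eqref{e.harnack}, there is a homogenized solution $v$ in $B_{r_k}$ with $|v-u^\ep|\leq C_1r_k^2\omega(r_k)$. After rescaling, apply Lemma~\ref{l.stab} to $u^{t_k}$ and $v$ with $\eta=(A_1+C_1)\omega(r_k)$. Since $\omega(r_k)\leq\theta^\nu\omega(r_{k+1})$, we obtain $t_{k+1}$ with
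\[
\|u^\ep-u^{t_{k+1}}\|_{L^\infty(B_{r_{k+1}})}\leq\theta^\nu\bigl(C_2(A_1+C_1)+C_1\theta^{-2}\bigr)r_{k+1}^2\omega(r_{k+1}).
\]
The induction closes if $C_2\theta^\nu\leq\frac12$ and $A_1\geq3C_1\theta^{-2}$.

We have $\sigma r_N\leq D(r_N)$, and $r_j\omega(r_j)\leq C(D(r_j)-D(r_{j+1}))$ for $j<N$. Hence~\eqref{e.near} for $k=N-1$ and the second bound in~\eqref{e.induct} give $|t_k-t_*|\leq CD(r_k)$ for every $k<N$. In particular $|t_*|\leq CD(1)$. Since $|u^{t_k}-u^{t_*}|\leq Cr_k|t_k-t_*|$ in $B_{r_k}$, the estimate follows for $s=r_k$, $k<N$. It extends to all $s\geq r_N$ by the concavity of $D$. For $s\leq r_N$ we have $D(s)\geq\sigma s$.
\end{proof}

\subsection{Barriers}

In case (b) we compare $u^\ep$ with lifts of translates of $u$.

\begin{proof}[Proof of Proposition~\ref{p.core} in case \textup{(b)}]
By~\eqref{e.locate}, $|t_*|\leq\frac1{10}$ for small $\sigma$. Let $y=t_*e$, so that $\ell(y)=0$, and let $r_k=2^{-k}$. If $|t|\leq r_k$, then $u^t\leq16Kr_k^2$ in $B_{2r_k}(y)$. So, when $r_k\geq\mu$, Proposition~\ref{p.lift} gives a heterogeneous solution in $B_{r_k}(y)$ within $C_1\delta(r_k)$ of $Tu^t$. Define $t_0=0$, $m_0=(A+2K+C_1)\mu$, and
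\[
m_{k+1}=C_1\delta(r_k),\qquad b_k=\frac{6m_k}{c_0r_k^2},\qquad t_{k+1}=t_k+4K^2b_kr_k.
\]
Note that $m_{k+1}\leq m_k\leq C\mu r_k$. By~\eqref{e.sum}, $t_{k+1}\leq C\bar\mu$ as long as $r_k\geq\mu$. Hence there is $C_2$ such that $r_k\geq C_2\bar\mu$ implies
\[
t_{k+1}\leq r_k,\qquad b_k\leq1,\qquad K\mu(t_{k+1}-t_k)\leq\tfrac12c_0b_kr_k^2=3m_k.
\]
We claim that, for $r_k\geq C_2\bar\mu$,
\begin{equation}\label{e.sandwich}
Tu^{-t_k}-m_k\leq u^\ep\leq Tu^{t_k}+m_k\quad\text{in }\overline B_{r_k}(y).
\end{equation}
This holds for $k=0$. Assume it for $k$, and let $v_\pm$ be the lifts of $u^{\pm t_{k+1}}$ in $B_{r_k}(y)$. By~\eqref{e.shift},
\begin{align*}
(1+b_k)u^\ep&\leq(1+b_k)Tu^{t_k}+2m_k\leq Tu^{t_{k+1}}+5m_k\leq v_++6m_k,\\
(1+b_k)v_-&\leq(1+b_k)Tu^{-t_{k+1}}+2m_k\leq Tu^{-t_k}+5m_k\leq u^\ep+6m_k.
\end{align*}
Since $6m_k=c_0b_kr_k^2$, Lemma~\ref{l.comp}(b) yields $v_-\leq u^\ep\leq v_+$ in $B_{r_{k+1}}(y)$. This gives~\eqref{e.sandwich} for $k+1$.

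In $B_{r_k}(y)$ we have $|Tu^{\pm t_k}-u|\leq C\bar\mu r_k$. Therefore
\[
\|u^\ep-u\|_{L^\infty(B_r(y))}\leq C\bar\mu r\qquad\text{for }r\in[\bar\mu,1].
\]
If $|t_*|\geq\bar\mu$, take $r=2|t_*|$ and use~\eqref{e.locate} to get $t_*^2\leq C\bar\mu|t_*|$. Thus $|t_*|\leq C\bar\mu$. For $|t_*|+\bar\mu\leq s\leq\frac12$ we have $B_s\subset B_{2s}(y)$ and $|u-u^{t_*}|\leq C\bar\mu s$ in $B_s$, which gives the estimate. For smaller $s$ we have $D(s)\geq cs$.
\end{proof}

\subsection{Proofs of the theorems}

In periodic and random media we use Proposition~\ref{p.media} and put $D(s)=\min\{s,\bar\mu\}$.

\begin{proof}[Proof of Theorem~\ref{t.flat}]
Let $r_0$ be as in (C3). By~\eqref{e.harnack}, $u^\ep\leq C|x|^2$ in $B_2$. Since $D(s)\geq sD(1)$, we may assume that $D(1)$ is small. Let $u$ be the homogenized solution in $B_1$ equal to $u^\ep$ on $\partial B_1$. By Proposition~\ref{p.first}(a),
\[
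\|u^\ep-u\|_{L^\infty(B_1)}\leq C\cE(B_2)\leq CD(1).
\]

\emph{Step 1.} There is $\rho(\vartheta,d,\Lambda)\in(0,\frac18]$ such that $u$ is graphical in $B_{4\rho}$ when $D(1)$ is small enough. Otherwise there are coefficients and pairs $(u^{\ep_j},u_j)$ as above with $\|u^{\ep_j}-u_j\|_{L^\infty(B_1)}\to0$, such that $u_j$ is not graphical in $B_{1/j}$. Along a subsequence the homogenized matrices converge, and $u_j$ converges locally uniformly to a solution $u_\infty$ for the limit matrix. The functions $u^{\ep_j}$ have the same limit. Hence $u_\infty(0)=0$, and $0\in\varGamma(u_\infty)$ by~\eqref{e.nondeg}. Limits of zeros of $u^{\ep_j}$ are zeros of $u_\infty$, so Fatou's lemma gives $|\varLambda(u_\infty)\cap B_{r_0}|\geq\vartheta|B_{r_0}|$. By (C3), the origin is regular for $u_\infty$. So there is a fixed $r>0$ such that (C4) applies to $u_j$ in $B_r$ for all large $j$. This is a contradiction.

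\emph{Step 2.} Apply Proposition~\ref{p.core} after rescaling $B_{4\rho}$ to $B_4$. In general media the required smallness follows from $\rho\min\{1,\omega(\rho)\}\leq D(1)$. We obtain $y\in\varGamma(u)$ with $|y|\leq CD(1)$ and
\[
\|u^\ep-u(y+\cdot)\|_{L^\infty(B_s)}\leq CsD(s)\qquad\text{for }s\leq\rho/2.
\]
Let $h'$ attain the infimum in~\eqref{e.flat}, and call its value $I$. Then $\|u-h'\|_{L^2(B_1)}\leq I+CD(1)$. Since $s^3D(1)\leq sD(s)$, Lemma~\ref{l.taylor} gives $h\in\HH$ for which~\eqref{e.flat} holds when $s\leq s_0=\rho/25$.

For $s\in[s_0,\frac12]$, recall that $|u-h'|$ is a subsolution, so $|u^\ep-h'|\leq C(I+D(1))$ in $B_{1/2}$. Hence $|h-h'|\leq C(I+D(1))$ in $B_{s_0}$, and by homogeneity also in $B_{1/2}$. This gives~\eqref{e.flat} on the remaining scales.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rates}\textup{(ii)}]
The set $\varGamma(u)$ is compact in $U$. By (C4), there is $\rho>0$ such that $u$ is graphical in $B_{8\rho}(y)\subset U$ for every $y\in\varGamma(u)$. Let $\w$ be small. By part (i) and~\eqref{e.nondeg}, at distance at least $\rho/2$ from $\varGamma(u)$ the function $u^\ep$ is positive where $u$ is positive and vanishes where $u$ vanishes. So each $x_0\in\varGamma(u^\ep)$ lies in some $B_\rho(y)$. We apply Proposition~\ref{p.core} in $B_{4\rho}(x_0)$, using Proposition~\ref{p.first}(b), and get $|\ell(x_0)|\leq C\w$. Thus $x_0$ is within $C\w$ of the point $x_0-\ell(x_0)e$ of $\varGamma(u)$.

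Conversely, let $y\in\varGamma(u)$. Then $u^\ep(y+\rho e)>0$ and $u^\ep(y-\rho e)=0$. The segment between these points contains some $x_0\in\varGamma(u^\ep)$, and $|x_0-y|=|\ell(x_0)|\leq C\w$.
\end{proof}

\section{Correctors in periodic and random media}\label{s.media}

This section proves Proposition~\ref{p.media}. We work with $\a$ in the ball $B_{4/\ep}$ and put $R=100/\ep$. Rescaling to $\a^\ep$ multiplies $\mu$ and $\lambda$ by $\ep$.

Let $\nabla\phi_k$ be the periodic or stationary corrector gradients, and put $q_k=\a(e_k+\nabla\phi_k)-\ahom e_k$ and $G=(\nabla\phi_k,q_k)_k$. Let $P_\tau=e^{\tau\bar L}$ be the heat semigroup. Define a first-order operator $\cD$, acting on pairs $(F,q)$ of vector fields, and a field $\Psi$ by
\begin{equation}\label{e.Psi}
\cD(F,q)=\bigl(-\nabla\cdot\ahom F,\ ((\ahom\nabla)_iq_j-(\ahom\nabla)_jq_i)_{ij}\bigr),\qquad
\Psi=\int_0^\infty\cD P_\tau G\,d\tau.
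\end{equation}
Convergence is shown below. Since $\nabla\phi_k$ is a gradient, $\nabla\cdot q_k=0$, and $P_\tau G\to0$, the first component of $\Psi$ has gradient $\nabla\phi_k$ and the second has divergence $q_k$. So $\Psi=(\phi,\bS)$ satisfies~\eqref{e.pair}. Write $\Psi_t$ for the part of the integral over $\tau\geq t^2$. Heat kernel representations of this kind are standard~\cite{AKM2}.

Suppose that $\|G\|_{\underline L^2(B_r(x))}\leq C$ for all $r\geq m$. The De Giorgi and Caccioppoli estimates for $x_k+\phi_k$ give $\|G\|_{\underline L^2(B_r(x))}\leq C(m/r)^{1-\alpha}$ for $r\leq m$. Hence $|\nabla P_{r^2}G(x)|\leq Cr^{-1}(m/r)^{1-\alpha}$ for $r\leq m$, and
\begin{equation}\label{e.small}
|\Psi(x)-\Psi_m(x)|\leq C\int_0^m(m/r)^{1-\alpha}\,dr\leq Cm.
\end{equation}
We also need the following identity, which uses the symmetry of $\a$, the skew-symmetry of $\bS_k$, and the product rule:
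\begin{equation}\label{e.Q}
Q_{ijk}=\ahom_{ij}\phi_k-\bS_{k,ij}+\partial_l(\phi_i\bS_{k,jl})+\bN_{ijk},\qquad
\bN_{ijk}=\phi_kq_{i,j}-\phi_iq_{k,j}.
\end{equation}
The tensor $\bN$ is antisymmetric in $i$ and $k$.

\subsection{Periodic media}

Here $G$ is periodic with mean zero, so $\nabla P_\tau G$ decays exponentially. By~\eqref{e.small} with $m=1$, the field $\Psi$ is bounded, periodic and of mean zero. By~\eqref{e.Q}, the mean $\bc$ of $Q$ equals the mean of $\bN$, and so it is antisymmetric. The function $Q-\bc$ is the divergence of a periodic $L^2$ field. Therefore the left side of~\eqref{e.B} is at most $C/r$ for $r\geq1$, and (B) holds with $\mu=\lambda=C$.

\subsection{Random media}

A dilation by an integer reduces to a unit range of dependence. We may assume that $\kappa\leq\frac13$ and that $R$ is large. Write $X\leq\cO_s(\theta)$ if $\mathbb E\exp((X_+/\theta)^s)\leq2$. For $s\geq1$ such bounds can be summed and integrated. We use two known estimates.
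\begin{enumerate}
\item[(R1)] For $s\in[1,2)$, $r\geq1$ and $x\in\R^d$, we have $|P_{r^2}G(x)|\leq\cO_s(C(s)r^{-d/2})$. This is \cite[Theorem~1]{AKM1}, applied to translates of $\a$; see also~\cite{GO}.
\item[(R2)] For $s<d$ and $z\in\Z^d$, there is $\mathcal X(z)\leq\cO_s(C(s))$ such that $\|G\|_{\underline L^2(B_r(z))}\leq C$ for all $r\geq\mathcal X(z)$. This is the large-scale Lipschitz estimate \cite{AS}, \cite[Theorem~3.3]{AKM2} for the function $x_k+\phi_k$.
\end{enumerate}

\emph{Step 1: the size of the pair.} Write $P_{r^2}=P_{r^2/2}P_{r^2/2}$ and put the derivatives on the first kernel. By (R1), for $j\in\{1,2\}$ and $r\geq2$,
\[
\sup_{B_r(z)}|\nabla^jP_{r^2}G|\leq\cO_s(Cr^{-j-d/2}).
\]
If $d\geq3$, integration gives $\sup_{B_t(z)}|\Psi_t|\leq\cO_s(Ct^{1-d/2})$ for $t\geq2$. If $d=2$, we subtract the constant $\cD P_\tau G(0)$ from the integrand in~\eqref{e.Psi} for $\tau>R^2$, and use $j=2$ in that range. This gives $\sup_{B_t(z)}|\Psi_t|\leq\cO_s(C\log R)$ for $z\in B_R$ and $2\leq t\leq R$.

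Let $m=(\log R)^{1/d+\kappa/2}$. For $z\in\Z^d\cap B_R$ and dyadic $t\in[2,R]$, consider the inequalities $\mathcal X(z)\leq m$ and
\begin{align*}
&\sup_{B_m(z)}|\Psi_m|\leq m,\quad\sup_{B_t(z)}|\Psi_t|\leq t^{-1/2}\log R&&\text{if }d\geq3,\\
&\sup_{B_m(z)}|\Psi_m|\leq\log^2R&&\text{if }d=2.
\end{align*}
Take $s$ close to $2$ in (R1) and close to $d$ in (R2). Then each inequality fails with probability at most $2\exp(-c\log^{1+\kappa'}R)$, for some $\kappa'>0$. For example, the bound on $\Psi_m$ for $d\geq3$ fails with probability at most $2\exp(-cm^{sd/2})$. By a union bound, all of them hold outside an event of probability $O(R^{-n})$ for every $n$. We discard that event.

By~\eqref{e.small}, in $B_{R/2}$ we have $|\Psi|\leq Cm$ if $d\geq3$ and $|\Psi|\leq C\log^2R$ if $d=2$. For $d=2$ take $\mu=C\log^2R$ and $\lambda=R$. Then there is no ball to test in (B), and $\bar\mu\leq C\log^3R$, as required.

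From now on $d\geq3$, so that $m^2\leq\log R$. Let $r\geq\log^6R$, $B_r(x)\subset B_{4/\ep}$, and let $\Theta$ be as in~\eqref{e.B}.

\emph{Step 2: the first three terms of~\eqref{e.Q}.} The divergence term contributes at most $Cm^2/r$. For the first two terms, take a dyadic $t$ comparable to $r^{1/3}$. We have $\Psi-\Psi_t=\cD\int_0^{t^2}P_\tau G\,d\tau$, and $\|P_\tau G\|_{\underline L^1(B_r(x))}\leq C$ for $\tau\leq t^2$. An integration by parts gives
\[
\Bigl|\fint_{B_r(x)}\Theta\Psi\Bigr|\leq t^{-1/2}\log R+Ct^2/r\leq Cr^{-1/6}\log R.
\]

\emph{Step 3: localization of $\bN$.} Let $l$ be dyadic with $l^5\leq r<(2l)^5$, so that $l\geq m$. Take a partition of unity $\zeta_z=\zeta((\cdot-z)/l)$, $z\in l\Z^d$, with $0\leq\zeta\in C_c^\infty((-1,1)^d)$. For each $z$, let $\tilde\phi_k$ solve the corrector equation in $z+(-2l,2l)^d$ with zero boundary values. Define $\tilde q_k$ and $\tilde\bN$ from $\tilde\phi$ as before, and put $Y_z=l^{-d}\int\zeta_z\tilde\bN$.

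Let $z\in B_{2r}(x)$. The difference $\phi_k-\tilde\phi_k$ is $\a$-harmonic with boundary values $\phi_k$. The maximum principle and the Caccioppoli inequality give
\[
|\phi-\tilde\phi|\leq Cm,\qquad\|\nabla(\phi-\tilde\phi)\|_{\underline L^2(z+(-l,l)^d)}\leq Cm/l.
\]
Write $\phi q-\tilde\phi\tilde q=(\phi-\tilde\phi)\nabla\cdot\bS+\tilde\phi(q-\tilde q)$, and integrate the first term by parts. We obtain
\begin{equation}\label{e.local}
\Bigl|l^{-d}\int\zeta_z\bN-Y_z\Bigr|\leq Cm^2/l.
\end{equation}

\emph{Step 4: concentration.} The $Y_z$ are identically distributed, and they are independent along each coset of $5l\Z^d$. The energy estimate and the Poincar\'e inequality give $|Y_z|\leq Cl$ deterministically. The tensor $\bc=\mathbb EY_0$ is antisymmetric in $i$ and $k$. Partition $l\Z^d$ into cubic blocks of side $l^3$, each with $l^{2d}$ sites. By Hoeffding's inequality on each coset, the average of $Y_z$ over a block is within $l^{-1}\log R$ of $\bc$, except with probability $C\exp(-c\log^2R)$. We also discard the event that this fails for some dyadic $l\leq R$ and some block in $B_R$.

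Now write $\int\Theta(\bN-\bc)=\sum_z\int\Theta\zeta_z(\bN-\bc)$. In the terms belonging to one block, replace $\Theta$ by its value at the center of the block. Since $|\bc|+\|\bN\|_{\underline L^1(B_{2r}(x))}\leq Cl$, this changes the average over $B_r(x)$ by at most $Cl^4/r\leq C/l$. Together with~\eqref{e.local} and the bound on block averages, this gives
\[
\Bigl|\fint_{B_r(x)}\Theta(\bN-\bc)\Bigr|\leq Cl^{-1}(1+m^2+\log R)\leq Cr^{-1/5}\log R.
\]
With Step 2, we see that (B) holds for $\mu=Cm$ and $\lambda=(C\log R)^6$. Hence
\[
\bar\mu\leq Cm\log\log R\leq C(\log R)^{1/d+\kappa}.
\]
This proves Proposition~\ref{p.media}.\qed

\section{The free boundary at the microscopic scale}\label{s.islands}

The mechanism in this section is that the positivity set surrounds a poorly conducting inclusion before it can fill it.

We say that $\a^\ep$ has the \emph{pattern of scale} $\rho$ in a ball if, within that ball, it equals $I_d$ on the sets $B_{\rho/8}(z)$, $z\in\rho\Z^d$, and equals $\Lambda I_d$ outside the sets $B_{\rho/6}(z)$. Let $A_z=\{\rho/5\leq|x-z|\leq\rho/4\}$. A site $z$ is \emph{wet} if $u^\ep>0$ on $A_z$. It is an \emph{island} if, in addition, $u^\ep=0$ in $B_{\rho/16}(z)$. Each island carries a component of $\varLambda(u^\ep)$ that lies between $B_{\rho/16}(z)$ and $B_{\rho/5}(z)$. The origin of the lattice plays no role.

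\begin{lemma}\label{l.islands}
There are $\Lambda_0(d)$ and $c(d)>0$ with the following property. Let $\Lambda\geq\Lambda_0$ and $\rho\leq cs$, and let $\a^\ep$ have the pattern of scale $\rho$ in $B_s(y)$. Suppose that, for some unit vector $\n$, a solution in $B_s(y)$ satisfies
\begin{equation}\label{e.sides}
u^\ep>0\ \text{ where }(x-y)\cdot\n>\frac s{10d},\qquad
u^\ep=0\ \text{ where }(x-y)\cdot\n<-\frac s{10d}.
\end{equation}
Then there are at least $c(s/\rho)^{d-1}$ islands $z$ with $B_\rho(z)\subset B_s(y)$.
\end{lemma}

\begin{proof}
Let $\rho=1$. We first show that a wet site $z$ with a neighbor $z'$ that is not wet is an island. Remove the closed balls $\overline B_{1/6}(z'')$, $z''\in\Z^d$, from the cube $z+(-\frac32,\frac32)^d$. The remaining set is open, it contains $A_z\cup A_{z'}$, and it is connected because $d\geq2$. In this set $0\leq\Delta u^\ep\leq1/\Lambda$. Since $u^\ep$ has a zero on $A_{z'}$, the Harnack inequality gives $u^\ep\leq C(d)/\Lambda$ on $A_z$. The same bound holds in $B_{1/4}(z)$ by the maximum principle. In $B_{1/8}(z)$ the operator is the Laplacian, so~\eqref{e.nondeg} holds there with a constant depending only on $d$. For large $\Lambda$ we conclude that $u^\ep=0$ in $B_{1/16}(z)$.

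Now choose $i$ with $|\n\cdot e_i|\geq d^{-1/2}$. At least $cs^{d-1}$ lattice lines parallel to $e_i$ contain a site $z\in B_{s/(20d)}(y)$. By~\eqref{e.sides}, one of the sites nearest to $z\pm\frac s2e_i$ is wet and the other is not. So each of these lines contains an island.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.islands}]
Let $\Lambda=\Lambda_0$. Let $\a=aI_d$, where $a$ is smooth and periodic, takes values in $[1,\Lambda]$, and has the pattern of scale $1$.

(i) By Theorem~\ref{t.flat}, $|u^\ep-h_\n|\leq C(s+\ep/s)s^2$ in $B_{2s}$ for some $\n$. When $s$ and $\ep/s$ are small, this and~\eqref{e.nondeg} imply~\eqref{e.sides}. Apply Lemma~\ref{l.islands} with $\rho=\ep$.

(ii) For $\tau\in[0,2]$, let $u_\tau$ be the heterogeneous solution in $B_8$ with boundary values $h_e(\cdot+\tau e)$. It is nondecreasing in $\tau$, and it is continuous in $\tau$ by Lemma~\ref{l.comp}(a). Proposition~\ref{p.first}(b), rescaled, gives
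\begin{equation}\label{e.family}
|u_\tau-h_e(\cdot+\tau e)|\leq C\ep.
\end{equation}
For small $\ep$, Lemma~\ref{l.islands} gives an island $z\in B_{1/2}$ of $u_0$, while $u_2>0$ in $B_1$. Let $\tau_*<2$ be the largest $\tau$ for which $u_\tau$ has a zero $x_0\in\overline B_{\ep/5}(z)$. Since $u_{\tau_*}\geq u_0>0$ on $A_z$, the point $x_0$ lies in the open ball.

Suppose that $u_{\tau_*}$ vanished on a ball inside $B_{\ep/5}(z)$. By continuity and~\eqref{e.nondeg}, $u_\tau$ would vanish at its center for $\tau$ slightly above $\tau_*$, which is impossible. So in $B_{\ep/5}(z)$ the contact set of $u_{\tau_*}$ coincides with its free boundary and has measure zero. On the other hand, by~\eqref{e.family} and~\eqref{e.nondeg}, we have $x_0\cdot e+\tau_*\leq C\sqrt\ep$, and $u_{\tau_*}=0$ in $B_2\cap\{x\cdot e+\tau_*<-C\sqrt\ep\}$. Hence~\eqref{e.density} holds at $x_0$ with $\vartheta=\frac14$ when $\ep$ is small.
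\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}\textup{(i)} and \textup{(ii)}]
Let $z$ be an island of scale $\rho$ such that $u$ is graphical in $B_\rho(z)$. We claim that
\begin{equation}\label{e.lower}
d_H(\varGamma(u^\ep),\varGamma(u))\geq\rho/32,\qquad|(\varLambda(u^\ep)\triangle\varLambda(u))\cap B_{\rho/4}(z)|\geq c\rho^d.
\end{equation}
The line $z+\R e$ meets $\varGamma(u^\ep)\cap B_{\rho/4}(z)$ at two points at distance at least $\rho/8$. At one of them $|\ell|\geq\rho/16$, which gives the first bound. On each line parallel to $e$ through $B_{\rho/32}(z)$, the set $\{\ell\leq0\}$ is a half-line. It either misses the chord in $B_{\rho/16}(z)$ or contains a chord of $A_z$. This gives the second bound.

(i) Fix $y\in\varGamma(u)$ with normal $\n$, and a small $s>0$. By Theorem~\ref{t.rates}, \eqref{e.sides} holds for small $\ep$. Lemma~\ref{l.islands} gives $c\ep^{1-d}$ islands, and we apply~\eqref{e.lower} to each of them.

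(ii) Let $\rho=\ep(b|\log\ep|)^{1/d}$ and $s=\rho/c(d)$, where $b>0$ is small. For small $\ep$, we can force the pattern of scale $\rho$ in a ball $B_s(y)$ by prescribing $\a$ on at most $Cb|\log\ep|$ cubes. If $b$ is small enough, this has probability at least $\ep^{1/4}$. There are at least $c\ep^{-1/2}$ points of $\varGamma(u)$ at mutual distance at least $\sqrt\ep$, and the corresponding events are independent. So, with probability tending to one, the pattern occurs at some $y\in\varGamma(u)$ and the conclusion of Theorem~\ref{t.rates}(i) holds.

If $d_H(\varGamma(u^\ep),\varGamma(u))>s/(40d)$, we are done. Otherwise, consider the two regions $\{\pm\ell>s/(20d)\}$ in a neighborhood of $y$ of fixed size, chosen so that both are connected. Neither meets $\varGamma(u^\ep)$. By Theorem~\ref{t.rates}(i) and~\eqref{e.nondeg}, $u^\ep$ is positive at some point of the upper region and vanishes at some point of the lower one. Hence it is positive throughout the first and vanishes throughout the second. In $B_s(y)$ we have $\ell=|\nabla\ell(y)|\,(x-y)\cdot\n+O(s^2)$ with $|\nabla\ell(y)|\geq1$, so~\eqref{e.sides} holds. Lemma~\ref{l.islands} gives an island, and~\eqref{e.lower} completes the proof.
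\end{proof}

\appendix
\section{Two explicit examples}

\subsection{A laminate}

Let $\a=a(x_1)I_d$, where $a$ is $1$-periodic, equal to $2$ on $[0,\frac12)$ and to $1$ on $[\frac12,1)$. Then
\[
u^\ep(x)=\int_0^{(x_1)_+}\frac{t}{a(t/\ep)}\,dt
\]
is a solution, and $|u^\ep-h_{e_1}|\leq C\ep$ in $B_1$. At a point with $x_1\in\ep\mathbb N$, its second difference with step $\ep e_1/2$ equals $-\ep x_1/4+O(\ep^2)$. For any $h\in\HH$ the same difference is $O(\ep^2)$. Therefore $\|u^\ep-h\|_{L^\infty(B_s)}\geq c\ep s$ for $s\geq C\ep$, and the last term in~\eqref{e.flat} is sharp in periodic media. The exponent $3$ in the first term is sharp already for the Laplacian, since free boundaries can be curved.

\subsection{Bounded correctors do not remove the logarithm}

\begin{proof}[Proof of Theorem~\ref{t.sharp}\textup{(iii)}]
Use polar coordinates $(r,\theta)$ in $\R^2$. Let $m$ be smooth, with $m(r)=0$ for $r\leq1$ and $m(r)=\log r$ for $r\geq2$. For a small $b>0$, put $\ell(y)=y_2+b\,m(|y|)$ and $v=\frac12\ell_+^2$. Then
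\[
\Delta v=f\chi_{\{v>0\}},\qquad f=|\nabla\ell|^2+\ell\Delta\ell.
\]
Here $f=1$ for $r\leq1$, and $f=1+2br^{-1}\sin\theta+b^2r^{-2}$ for $r\geq2$. In particular $|f-1|+|\partial_\theta f|\leq Cb/(1+r)$.

Let $Y$ send $(r,\theta)$ to $(\varrho,\theta)$, where $\varrho^2=2\int_0^rf(t,\theta)\,t\,dt$. Then $Y$ is the identity in $B_1$, $\det\nabla Y=f$, and $|Y(y)-y|+|\nabla Y-I_2|\leq Cb$. So $Y$ is a smooth diffeomorphism of $\R^2$. Put
\[
X=Y^{-1},\qquad\a=2\det(\nabla X)\,(\nabla X)^{-1}(\nabla X)^{-T},\qquad u^1=\tfrac12v\circ X.
\]
We have $I_2\leq\a\leq3I_2$, and a change of variables gives $\nabla\cdot\a\nabla u^1=\chi_{\{u^1>0\}}$. The field $\phi=X-x$ is bounded, and
\[
\a(e_1+\nabla\phi_1)=2e_1+2(\partial_2\phi_2,-\partial_1\phi_2),\qquad
\a(e_2+\nabla\phi_2)=2e_2-2(\partial_2\phi_1,-\partial_1\phi_1).
\]
This is~\eqref{e.pair} with $\ahom=2I_2$, $\bS_{1,12}=2\phi_2$ and $\bS_{2,12}=-2\phi_1$. Hence $C\ep/t$ is a rate at every point.

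The solution $u^\ep=\ep^2u^1(\cdot/\ep)$ has $0\in\varGamma(u^\ep)$, and
\[
u^\ep(x)=\tfrac14\bigl(x_2+b\ep\log(|x|/\ep)+O(\ep)\bigr)_+^2\qquad\text{for }|x|\geq C\ep.
\]
So~\eqref{e.density} holds with $\vartheta=\frac14$ for small $\ep$, and $|u^\ep-h_{e_2}|\leq C\ep|\log\ep|$ in $B_1$. All elements of $\HH$ have the same mean over $\partial B_s$. For $s\geq C\ep$, the mean of $u^\ep$ exceeds it by at least $c\ep s\log(s/\ep)$.
\end{proof}

\end{document}
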